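\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}

\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\End}{End}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Bf}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
\newtheorem{ex}[deff]{Example}
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
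\newtheorem{cor}[deff]{Corollary}
\numberwithin{equation}{section}

\title{$L^p$ Boundedness of Szeg\H{o} Projections on Quadratic CR Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every quadratic CR manifold and every degree $q$, we determine whether the Szeg\H{o} projection onto the harmonic $(0,q)$-forms is bounded on $L^p$, $p\neq 2$. For functions, boundedness holds exactly when the cone of positive definite Levi forms is polyhedral or empty. We deduce that products of balls are the only homogeneous Siegel domains, and the only bounded symmetric domains, whose Cauchy--Szeg\H{o} projection is bounded on $L^p$ for some $p\neq2$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be an open convex cone in $\R^m$ which contains no lines, and let $\Omega'$ be its open dual cone. By the Paley--Wiener theorem, the Cauchy--Szeg\H{o} projection of the tube $\R^m+i\Omega$ is the Fourier multiplier operator with symbol $\chi_{\Omega'}$. If $\Omega$ is polyhedral, M.~Riesz's theorem shows that this operator is bounded on $L^p$ for $1<p<\infty$. If $\Omega$ is an irreducible symmetric cone of rank at least $2$, it is bounded only for $p=2$, as a consequence of Fefferman's work on the ball multiplier (cf.~\cite{Fefferman,BB,BG}).

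Here we shall solve the corresponding problem for a quadratic CR manifold
\[
\{(\zeta,z)\in E\times F_\C\colon \Im z=\Phi(\zeta,\zeta)\},
\]
where $E$ is a complex Hilbert space, $F$ is a real vector space, both finite-dimensional, and $\Phi\colon E\times E\to F_\C$ is hermitian. For $\lambda\in F'$, let $A_\lambda$ be the self-adjoint operator which represents the Levi form $\langle\lambda,\Phi\rangle$. Let $\Lambda_q$ be the cone where $A_\lambda$ is invertible and has exactly $q$ negative eigenvalues. Peloso and Ricci~\cite{PR} showed that the Kohn Laplacian has a non-trivial $L^2$ kernel on $(0,q)$-forms precisely when $\Lambda_q\neq\emptyset$. The orthogonal projection onto this kernel is the Szeg\H{o} projection in degree $q$. Restricting the projection of degree $0$ to a convex subcone of $\Lambda_0$, one obtains the Cauchy--Szeg\H{o} projections of all Siegel domains.

Boundedness on $L^p$, $1<p<\infty$, is classical on the Heisenberg group (cf.~\cite{KV}). Nagel, Ricci, and Stein~\cite{NRS} developed the theory of flag kernels to treat the case in which the $A_\lambda$ are simultaneously diagonal; see also~\cite{WW} for a family of Siegel domains of this kind. Boggess and Raich~\cite{BR} studied the case in which $A_\lambda$ is invertible for every $\lambda\neq0$. On the negative side, Ballesta Yag\"ue and Garrig\'os~\cite{BG} answered a question of B\'ekoll\'e and Bonami~\cite{BB} by showing that only the trivial $L^p$--$L^r$ estimates hold on irreducible bounded symmetric domains of \emph{tube type} and rank at least $2$. Calzi and Peloso~\cite[Section 5]{CP} applied Fefferman's theorem to the projections associated with curved compact convex subsets of $\Lambda_0$. These negative results rely on the curvature of the boundary of the spectrum at points where the Levi form is non-degenerate. They do not apply to $\Lambda_q$ itself, since $A_\lambda$ degenerates on the whole of $\partial \Lambda_q$. As far as we know, the problem has remained open even for the symmetric domains of higher rank which are not of tube type.

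We shall prove that the Szeg\H{o} projection in degree $q$ is bounded on $L^p$ either for every $p\in(1,\infty)$ or for $p=2$ only. The first case occurs if and only if $\Lambda_q$ is, up to a negligible set, a finite union of polyhedral cones on each of which
\[
-\kappa\abs{A_{\mu+\mu'}}\leqslant A_\mu\leqslant \kappa \abs{A_{\mu+\mu'}}
\]
for some constant $\kappa$ and all $\mu,\mu'$ (cf.~Theorem~\ref{teo:main}). The same criterion holds for every open semialgebraic subcone of $\Lambda_q$; we make no claim about subcones which are not semialgebraic. When $q=0$ the inequality is automatic, so that polyhedrality is necessary and sufficient, whether or not the Levi forms can be diagonalized simultaneously (cf.~Corollary~\ref{cor:1}). This settles the problem for all homogeneous Siegel domains, and extends the result of~\cite{BG} to all bounded symmetric domains which are not products of balls (cf.~Corollaries~\ref{cor:2} and~\ref{cor:3}). In intermediate degrees polyhedrality is not sufficient: the projection may be unbounded even when $\Lambda_q$ is a half-plane (cf.~Example~\ref{ex:1}).

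Our starting point is the method used by Calzi~\cite{Calzi} to prove Paley--Wiener--Schwartz theorems on quadratic CR manifolds. One applies Euclidean Fourier analysis on the slices $\{\zeta\}\times F$, and the CR equations then attach a Gaussian on $E$ to each frequency $\lambda$. Our kernel estimates are also modelled on~\cite[Proposition 5.2 and Lemma 5.4]{Calzi}. We add a study of the ellipsoids on which these Gaussians concentrate. Either they are all adapted to finitely many bases of $E$, or they contain, in the limit, the orbit of a ball under a unipotent group (cf.~Proposition~\ref{prop:dich}). In the first case a maximal theorem is available, which we combine with Littlewood--Paley theory in the manner of C\'ordoba and R.~Fefferman~\cite{CF}. In the second case we use Besicovitch sets as in~\cite{Fefferman}, but in the complex tangential directions $E$ rather than in $F$.

Section~\ref{sec:2} describes the projections and collects two auxiliary tools. Section~\ref{sec:3} is devoted to the dichotomy for ellipsoids. In Section~\ref{sec:4} we state and prove the main theorem, and in Section~\ref{sec:5} we apply it to Siegel domains and to bounded symmetric domains.

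\section{Szeg\H{o} Projections on Quadratic CR Manifolds}\label{sec:2}

In this section we fix our notation, which follows~\cite{Calzi} where possible, and describe the Szeg\H{o} projections by means of the partial Fourier transform. We then prove a perturbation lemma for self-adjoint operators and recall Besicovitch's construction.

\subsection{Basic Notation}

Let $n\geqslant 0$ be the complex dimension of $E$, and let $m\geqslant 1$ be the dimension of $F$. Hermitian maps are linear in the first variable, and $\Phi(\zeta)\coloneqq\Phi(\zeta,\zeta)$. By means of $(\zeta,x)\mapsto(\zeta,x+i\Phi(\zeta))$, we identify our manifold with the group $\Nc=E\times F$, whose product is
\[
(\zeta,x)(\zeta',x')=(\zeta+\zeta',x+x'+2\Im\Phi(\zeta,\zeta'))
\]
and whose Haar measure is Lebesgue measure. The CR structure is given by the left-invariant vector fields $\overline{Z_v}=\frac12(\partial_v+i\partial_{iv})-i\Phi(\zeta,v)\partial_F$, $v\in E$. We regard $(0,q)$-forms as functions with values in $\bigwedge^qE$, so that $\overline\partial_bf=\sum_j v_j\wedge\overline{Z_{v_j}}f$ for any orthonormal basis $(v_j)$ of $E$. The Kohn Laplacian is $\Box_b=\overline\partial_b\overline\partial_b^*+\overline\partial_b^*\overline\partial_b$.

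For $\lambda\in F'$, define $A_\lambda$, $Q_\lambda$, and $\Ec_\lambda$ by
\[
\langle A_\lambda\zeta\vert\zeta'\rangle=\langle\lambda_\C,\Phi(\zeta,\zeta')\rangle,\qquad Q_\lambda(\zeta)=\langle \abs{A_\lambda}\zeta\vert\zeta\rangle,\qquad \Ec_\lambda=\{\zeta\in E\colon Q_\lambda(\zeta)\leqslant1\}.
\]
The sets $\Lambda_0,\dots,\Lambda_n$ defined in the Introduction are open semialgebraic cones. Observe that, if $\lambda\in\overline{\Lambda_q}$ and $A_\lambda$ is invertible, then $\lambda\in \Lambda_q$. We refer to~\cite{BCR} for the basic properties of semialgebraic sets.

A \emph{polyhedral cone} will be a non-empty intersection of a finite (possibly empty) family of open half-spaces whose boundaries contain $0$. We say that an operator $S$ on $L^2$ is bounded on $L^p$ if $\norm{Sf}_p\leqslant C\norm{f}_p$ for every $f\in L^2\cap L^p$.

\subsection{The Partial Fourier Transform}

We write $f^\lambda(\zeta)=\int_Ff(\zeta,x)\ee^{-i\langle\lambda,x\rangle}\,\dd x$, so that
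\begin{equation}\label{eq:conv}
(f*\psi)^\lambda(\zeta)=\int_E\psi^\lambda(\zeta-\omega)\,\ee^{2i\langle\lambda,\Im\Phi(\zeta,\omega)\rangle}f^\lambda(\omega)\,\dd\omega .
\end{equation}
Take $\lambda\in\Lambda_q$, and choose orthonormal coordinates in which $A_\lambda$ is diagonal, with eigenvalues $a_j$. Let $P_\lambda$ be the orthogonal projection of $L^2(E)$ onto the closed span of the pairwise orthogonal functions
\begin{equation}\label{eq:fock}
\ee^{-Q_\lambda(\zeta)}\prod_{a_j>0}\zeta_j^{\alpha_j}\prod_{a_j<0}\overline{\zeta_j}^{\,\alpha_j}\qquad(\alpha\in\mathbb N^n).
\end{equation}
The formula for the reproducing kernel of the Fock space, applied in each variable, gives
\begin{equation}\label{eq:P}
P_\lambda u(\zeta)=\int_E\gamma_\lambda(\zeta-\omega)\,\ee^{2i\langle\lambda,\Im\Phi(\zeta,\omega)\rangle}u(\omega)\,\dd\omega,\qquad \gamma_\lambda\coloneqq\frac{2^n}{\pi^n}\det\abs{A_\lambda}\,\ee^{-Q_\lambda}.
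\end{equation}
Let $\Pi_\lambda$ be the $q$-th exterior power of $\frac12(I-\sgn A_\lambda)$, which is an orthogonal projection of rank one in $\bigwedge^qE$, and set $T_\lambda\coloneqq P_\lambda\otimes\Pi_\lambda$. By~\eqref{eq:P}, if $u$ is bounded and compactly supported, then $\lambda\mapsto T_\lambda u$ is a smooth map from $\Lambda_q$ into $L^p(E;\bigwedge^qE)$ for every $p\in[1,\infty]$.

\begin{deff}
For an open cone $\Gamma\subseteq\Lambda_q$, we denote by $S_\Gamma$ the orthogonal projection in $L^2(\Nc;\bigwedge^qE)$ such that $(S_\Gamma f)^\lambda=\chi_\Gamma(\lambda)T_\lambda f^\lambda$ for almost every $\lambda$.
\end{deff}

The next result is due to Peloso and Ricci~\cite{PR}; cf.~also~\cite[Proposition 2.6]{Calzi} for $q=0$. We recall the computation in order to fix the signs.

\begin{prop}
The range of $S_{\Lambda_q}$ is the kernel of $\Box_b$ in $L^2(\Nc;\bigwedge^qE)$.
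\end{prop}

\begin{proof}
Fix $\lambda\in F'$ and an orthonormal eigenbasis $(v_j)$ of $A_\lambda$. The partial Fourier transform turns $\overline{Z_{v_j}}$ into $D_j=\partial/\partial\overline{\zeta_j}+a_j\zeta_j$. On the coefficient of $\bigwedge_{j\in J}v_j$, it turns $\Box_b$ into the elliptic operator $\sum_{j\notin J}D_j^*D_j+\sum_{j\in J}D_jD_j^*$. Integrating by parts against cut-off functions, we see that $u\in L^2(E)$ is annihilated by this operator if and only if $D_ju=0$ for $j\notin J$ and $D_j^*u=0$ for $j\in J$. This means that $\ee^{a_j\abs{\zeta_j}^2}u$ is holomorphic in $\zeta_j$ for $j\notin J$, and that $\ee^{-a_j\abs{\zeta_j}^2}u$ is antiholomorphic in $\zeta_j$ for $j\in J$. Non-zero solutions exist only if $a_j>0$ for $j\notin J$ and $a_j<0$ for $j\in J$, and in this case the solutions form the range of $P_\lambda$.
\end{proof}

Let $\Omega\subseteq F$ be a non-empty open convex cone which contains no lines, and assume that its open dual cone $\Omega'$ is contained in $\Lambda_0$. Then
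\[
D_\Omega\coloneqq\{(\zeta,z)\in E\times F_\C\colon\Im z-\Phi(\zeta)\in\Omega\}
\]
is a Siegel domain, and every Siegel domain (of type I or II) has this form. By the Paley--Wiener theorem for $H^2(D_\Omega)$ (cf.~\cite{KS}), the boundary values of $H^2(D_\Omega)$ form the range of $S_{\Omega'}$. Thus, $S_{\Omega'}$ is the Cauchy--Szeg\H{o} projection of $D_\Omega$.

\subsection{Relative Perturbations of Self-Adjoint Operators}

The point of the following lemma is that its bounds do not depend on the eigenvalues of $A$.

\begin{lem}\label{lem:pert}
Let $A$ be an invertible self-adjoint operator on $E$. Then, there are holomorphic maps $\sigma_A,\rho_A$ from $\{H\in\End(E)\colon\norm H<1/2\}$ into $\End(E)$, bounded by a constant which depends only on $n$, such that
\[
\sgn A_H=\sigma_A(H)\qquad\text{and}\qquad \abs{A_H}=\abs A^{1/2}\rho_A(H)\abs A^{1/2}
\]
whenever $H$ is self-adjoint, where $A_H\coloneqq A+\abs A^{1/2}H\abs A^{1/2}$.
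\end{lem}

\begin{proof}
For $s\in\R$, set $D(s)=\abs A(A-is)^{-1}$ and $W(s)=H(I+D(s)H)^{-1}$. Both operators have norm at most $1$. Since $A_H-is=\abs A^{1/2}(D(s)^{-1}+H)\abs A^{1/2}$, this operator is invertible and
\[
(A_H-is)^{-1}-(A-is)^{-1}=-(A-is)^{-1}\abs A^{1/2}W(s)\abs A^{1/2}(A-is)^{-1}.
\]
If $B$ is invertible and self-adjoint, then
\[
\sgn B=\frac1\pi\int_\R(B-is)^{-1}\,\dd s,\qquad \abs B=\frac1\pi\int_\R\big(I+is(B-is)^{-1}\big)\,\dd s,
\]
where the integrals are limits over symmetric intervals. Therefore, in an orthonormal eigenbasis of $A$, with eigenvalues $a_j$, we may define
\[
\begin{split}
\sigma_A(H)_{jk}&=\delta_{jk}\sgn a_j-\frac1\pi\int_\R\frac{\abs{a_ja_k}^{1/2}\,W_{jk}(s)}{(a_j-is)(a_k-is)}\,\dd s,\\
\rho_A(H)_{jk}&=\delta_{jk}-\frac1\pi\int_\R\frac{is\,W_{jk}(s)}{(a_j-is)(a_k-is)}\,\dd s.
\end{split}
\]
The first integral is bounded by $\pi$, by the Cauchy--Schwarz inequality. For the second one, set $a=\max(\abs{a_j},\abs{a_k})$. The integrand is bounded by $1/a$ for $\abs s\leqslant a$, and differs from $W_{jk}(s)/(is)$ by at most $3a/s^2$ for $\abs s>a$. In addition, $W(s)-W(-s)=W(s)(D(-s)-D(s))W(-s)$, so that
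\[
\int_a^\infty\norm{W(s)-W(-s)}\,\frac{\dd s}s\leqslant\sum_{l=1}^n\int_0^\infty\frac{2\abs{a_l}}{a_l^2+s^2}\,\dd s=n\pi.
\]
This proves the bounds. The same estimates show that the integrals converge uniformly in $H$, so that they are holomorphic.
\end{proof}

\subsection{Besicovitch's Construction}

\begin{lem}\label{lem:bes}
Take $r\in(1,\infty)$ and $L>0$. Then, there are finitely many $\tau_j\in[-1,1]$ and pairwise disjoint open rectangles $R_j\subseteq\R^2$ with the following properties. The long side of $R_j$ has length $4$ and is parallel to $(1,\tau_j)$, and
\[
\norm[\Big]{\sum_j\chi_{R'_j}}_r>L\,\norm[\Big]{\sum_j\chi_{R_j}}_r,
\]
where $R_j'$ is a translate of $R_j$ by a vector of length $8$ parallel to $(1,\tau_j)$.
\end{lem}

\begin{proof}
For every $\eta>0$, \cite[Theorem 1 of Chapter X, \S\ 1]{Stein} provides, after a dilation, congruent disjoint rectangles $R_j$ with long side $4$, and translates $R'_j$ by $8$ along that side, such that $\abs{\bigcup R'_j}\leqslant\eta\sum\abs{R_j}$. Discarding at most half of them, doubling $\eta$, and possibly interchanging the coordinates, we may assume that their slopes lie in $[-1,1]$. H\"older's inequality then gives $\norm{\sum\chi_{R'_j}}_r\geqslant\eta^{-1/r'}(\sum\abs{R_j})^{1/r}$.
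\end{proof}

\section{The Ellipsoids of the Levi Forms}\label{sec:3}

In this section we describe how the ellipsoids $\Ec_\lambda$ may degenerate. We identify $F'$ with $\R^m$ by means of an arbitrary basis, and we regard $E$ as a \emph{real} vector space.

\begin{prop}\label{prop:dich}
Let $\Gamma\subseteq\Lambda_q$ be an open semialgebraic cone, and set $\Gamma^\sharp\coloneqq\{\lambda\in\overline\Gamma\cap\Lambda_q\colon\lambda_1\cdots\lambda_m\neq0\}$. Then, at least one of the following holds:
\begin{enumerate}
\item[\textnormal{(a)}] there are $C>0$ and a finite set $\Bf$ of bases of $E$ such that for every $\lambda\in\Gamma$ there is $(e_a)\in\Bf$ with
\[
\max_a Q_\lambda(s_ae_a)\leqslant C\,Q_\lambda\Big(\sum_as_ae_a\Big)\qquad\text{for every }s\in\R^{2n};
\]
\item[\textnormal{(b)}] there are a non-zero nilpotent $X\in\End_\R(E)$, a sequence $(g_\nu)$ in $GL_\R(E)$ and, for every $t\in\R$, a sequence $(\lambda^\nu(t))$ in $\Gamma^\sharp$, such that
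\[
\lim_{\nu\to\infty}Q_{\lambda^\nu(t)}(g_\nu\zeta)=\abs{\ee^{tX}\zeta}^2\qquad\text{and}\qquad\lim_{\nu\to\infty}\frac{\lambda_i^\nu(t)}{\lambda_i^\nu(0)}=1
\]
for every $\zeta\in E$ and every $i=1,\dots,m$.
\end{enumerate}
\end{prop}

The idea that a rescaled algebraic curve in a linear group gives rise to a unipotent one-parameter subgroup comes from homogeneous dynamics (cf., e.g.,~\cite{Shah}).

\begin{proof}
\textsc{Step I.} We may assume that $n\geqslant1$ and $\Gamma\neq\emptyset$. The set
\[
Y=\{(\lambda,\abs{A_\lambda}^{1/2})\colon\lambda\in\overline\Gamma,\ \abs\lambda=1\}
\]
is compact and semialgebraic. We use two forms of resolution of singularities. First, a compact subanalytic set is the image of a compact real analytic manifold under an analytic map~\cite[Theorem 0.1]{BM}. Second, an analytic function which does not vanish identically on any component of an analytic manifold becomes locally a monomial times a unit, after composition with a suitable proper surjective analytic map~\cite[Corollary 4.9]{BM}.

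Discarding the components on which the function $\delta$ below vanishes identically, we obtain a compact analytic manifold $M$ and an analytic map $(\lambda,G)\colon M\to Y$ with the following properties. Its image contains every point of $Y$ lying over $\Gamma^\sharp$, and every point of $M$ is the centre of coordinates $u=(u_1,\dots,u_k)$ in which $\delta\coloneqq\lambda_1\cdots\lambda_m\det_\R G$ is a monomial times a unit. Each factor of $\delta$ then has the same form. Observe that $Q_{\lambda(u)}(\zeta)=\abs{G(u)\zeta}^2$. In each chart, consider
\[
L_i\coloneqq u_i(\partial_iG)G^{-1}\qquad(i=1,\dots,k),
\]
which is the quotient of an analytic map by a monomial.

\textsc{Step II.} Assume that all the $L_i$ are analytic near the centre of every chart, and let us prove (a). Fix a chart and write $G(u)=\sum_\alpha u^\alpha G_\alpha$. The $\R[u]$-module generated by the $u^\alpha\,\ell\circ G_\alpha$, where $\ell$ runs through the dual $E'$, is a submodule of the noetherian module $\R[u]\otimes E'$. It is therefore generated by those elements with $\abs\alpha\leqslant N$, for some $N$. Comparing the coefficients of $u^\alpha$, we see that $G_\alpha$ vanishes on the intersection of the $\ker G_\beta$ with $\beta\leqslant\alpha$ and $\abs\beta\leqslant N$. Only finitely many such sets of indices $\beta$ occur, so that
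\[
\abs{G_\alpha\zeta}\leqslant C\norm{G_\alpha}\sum_{\beta\leqslant\alpha,\ \abs\beta\leqslant N}\abs{G_\beta\zeta},
\]
with $C$ independent of $\alpha$ and $\zeta$. Set $\norm\zeta_u\coloneqq\sum_{\abs\beta\leqslant N}\abs{u^\beta G_\beta\zeta}$. Then, $\abs{u^\alpha G_\alpha\zeta}\leqslant C\norm{G_\alpha}\abs u^{\abs\alpha-N}\norm\zeta_u$ for $\abs\alpha>N$ and $\abs u\leqslant1$. Since $\norm{G_\alpha}$ grows at most exponentially, for every polynomial $P$ we have
\begin{equation}\label{eq:tail}
\sum_{\abs\alpha>N}\abs{P(\alpha)}\,\abs{u^\alpha G_\alpha\zeta}\leqslant C_P\abs u\,\norm\zeta_u
\end{equation}
for small $u$. In particular, $\abs{G(u)\zeta}\leqslant C\norm\zeta_u$.

Conversely, fix $\beta$ with $\abs\beta\leqslant N$, and choose $P$ so that $P(\beta)=1$ and $P(\alpha)=0$ for every other $\alpha$ with $\abs\alpha\leqslant N$. Since $u_i\partial_iG=L_iG$, by induction there is an analytic map $L_P$ such that
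\[
\sum_\alpha P(\alpha)u^\alpha G_\alpha=P(u_1\partial_1,\dots,u_k\partial_k)G=L_PG.
\]
Hence, \eqref{eq:tail} gives $\abs{u^\beta G_\beta\zeta}\leqslant C\abs{G(u)\zeta}+C\abs u\,\norm\zeta_u$. Summing over $\beta$, we find that $\norm\zeta_u\leqslant C\abs{G(u)\zeta}$ for small $u$.

By compactness and homogeneity, there is then a finite subset $\mathcal L$ of $E'$ such that every $Q_\lambda$, $\lambda\in\Gamma^\sharp$, is comparable to $\sum_{\ell\in\mathcal L}(c_\ell\ell)^2$ for some $c_\ell=c_\ell(\lambda)\geqslant0$, with uniform constants. Choose $2n$ of the forms $c_\ell\ell$, say $c_a\ell_a$, whose determinant has maximal absolute value. By Cramer's rule, the other ones are linear combinations of these with coefficients in $[-1,1]$. Thus, $Q_\lambda$ is uniformly comparable to $\sum_a(c_a\ell_a)^2$, and the inequality in (a) holds for the basis dual to $(\ell_a)$. Only finitely many bases arise in this way, so that the assertion extends by continuity from $\Gamma\cap\Gamma^\sharp$ to $\Gamma$.

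\textsc{Step III.} Assume that some $L_i$ is not analytic at the centre of some chart, and let us prove (b). Write $(\partial_iG)G^{-1}=u^{-\beta}W(u)$, where $\beta\in\Z^k$ and $W$ is analytic and not divisible by any coordinate. Then, there is $j$ such that either $j\neq i$ and $\beta_j\geqslant1$, or $j=i$ and $\beta_j\geqslant2$. Choose a point $u^0$ of the chart such that $W(u^0)\neq0$ and such that $u_j^0$ is its only vanishing coordinate. Near $u^0$, the vector field $V=u_j^{\beta_j}\partial_i$ satisfies
\[
VG=X_1G,\qquad\text{where $X_1$ is analytic and }X\coloneqq X_1(u^0)\neq0.
\]
In both cases, $V$ maps the ideal $(u_j^d)$ into $(u_j^{d+1})$ for every $d\geqslant0$. Now, $V^dG=X_dG$, with $X_{d+1}=VX_d+X_dX_1$, so that $X_d(u^0)=X^d$. On the other hand, $V^dG$ is divisible by $u_j^d$, while $G^{-1}$ has a pole of finite order along $\{u_j=0\}$. Hence, $X_d(u^0)=0$ for large $d$, and $X$ is nilpotent.

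Let $(\mathbf e_l)$ be the canonical basis of $\R^k$, and set $u^\nu(t)=u^0+\nu^{-1}\mathbf e_j+t\nu^{-\beta_j}\mathbf e_i$. Then, $u_l^\nu(t)/u^\nu_l(0)\to1$ for every $l$, locally uniformly in $t$. Since the factors of $\delta$ are monomials times units, $\lambda^\nu(t)\coloneqq\lambda(u^\nu(t))$ belongs to $\Gamma^\sharp$ for large $\nu$, and $\lambda_l^\nu(t)/\lambda_l^\nu(0)\to1$ for every $l$. Finally, set $g_\nu=G(u^\nu(0))^{-1}$ and $H_\nu(t)=G(u^\nu(t))g_\nu$. Then, $H_\nu(0)=I$ and
\[
H_\nu'(t)=(\nu u_j^\nu(t))^{-\beta_j}X_1(u^\nu(t))\,H_\nu(t).
\]
The coefficient of this equation converges to $X$ locally uniformly, so that $H_\nu(t)\to\ee^{tX}$. Since $Q_{\lambda^\nu(t)}(g_\nu\zeta)=\abs{H_\nu(t)\zeta}^2$, this proves (b).
\end{proof}

\section{Boundedness on $L^p$}\label{sec:4}

In this section we characterize the semialgebraic cones $\Gamma$ for which $S_\Gamma$ is bounded on $L^p$.

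\begin{deff}
We say that a polyhedral cone $\Gamma_0\subseteq\Lambda_q$ is \emph{cancellation-free} if there is $\kappa>0$ such that
\[
\abs{\langle\mu,\Phi(\zeta)\rangle}\leqslant\kappa\,Q_{\mu+\mu'}(\zeta)
\]
for every $\mu,\mu'\in\Gamma_0$ and every $\zeta\in E$.
\end{deff}

This holds with $\kappa=1$ for every polyhedral cone in $\Lambda_0$. It also holds with $\kappa=1$, in every degree, if the $A_\lambda$ commute, since the eigenvalues are then linear functions of constant sign on $\Gamma_0$.

\begin{teo}\label{teo:main}
Take $q\in\{0,\dots,n\}$, and let $\Gamma$ be an open semialgebraic cone contained in $\Lambda_q$, for instance $\Lambda_q$ itself. Then, the following conditions are equivalent:
\begin{enumerate}
\item[\textnormal{(1)}] $S_\Gamma$ is bounded on $L^p$ for every $p\in(1,\infty)$;
\item[\textnormal{(2)}] $S_\Gamma$ is bounded on $L^p$ for some $p\in[1,\infty]$, $p\neq2$;
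\item[\textnormal{(3)}] $\Gamma$ differs by a negligible set from a finite union of cancellation-free polyhedral cones contained in $\Lambda_q$.
\end{enumerate}
\end{teo}

We first prove three lemmas, in which we assume that $\Gamma$ is as in the theorem and that \emph{$S_\Gamma$ is bounded on $L^p$ for some $p\in(2,\infty)$}. We set $r\coloneqq p/2$. The first lemma transfers this assumption to $E$, by an argument in the spirit of de Leeuw~\cite{deLeeuw}.

\begin{lem}\label{lem:ell}
There is $C>0$ such that
\begin{equation}\label{eq:ell}
\norm[\Big]{\sum_jc_j\chi_{\omega_j+12\Ec_{\lambda^j}}}_{L^r(E)}\leqslant C\,\norm[\Big]{\sum_jc_j\chi_{\omega_j+\Ec_{\lambda^j}}}_{L^r(E)}
\end{equation}
for all finite families of $\lambda^j\in\overline\Gamma\cap\Lambda_q$, $\omega_j\in E$, and $c_j\geqslant0$.
\end{lem}

\begin{proof}
Take bounded compactly supported functions $u_1,\dots,u_J\colon E\to\bigwedge^qE$, and assume first that $\lambda^1,\dots,\lambda^J$ belong to $\Gamma$ and are linearly independent over $\mathbb Q$. Fix a non-zero function $\varphi$ on $F$ with $\widehat\varphi\in C^\infty_c(F')$, and set
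\[
f_\eps(\zeta,x)=\varphi(\eps x)\sum_j\ee^{i\langle\lambda^j,x\rangle}u_j(\zeta).
\]
For small $\eps>0$,
\[
S_\Gamma f_\eps(\,\cdot\,,x)=\sum_j\frac{\ee^{i\langle\lambda^j,x\rangle}}{(2\pi)^m}\int_{F'}\widehat\varphi(\mu)\ee^{i\langle\mu,\eps x\rangle}T_{\lambda^j+\eps\mu}u_j\,\dd\mu.
\]
Integrating by parts, we see that this function differs from $\varphi(\eps x)\sum_j\ee^{i\langle\lambda^j,x\rangle}T_{\lambda^j}u_j$ by $O(\eps(1+\eps\abs x)^{-m-1})$ in $L^p(E)$. Next, if $h$ is a continuous function on the torus $\mathbb T^J$, then
\[
\lim_{\eps\to0^+}\eps^m\int_F\abs{\varphi(\eps x)}^p\,h\big(\ee^{i\langle\lambda^1,x\rangle},\dots,\ee^{i\langle\lambda^J,x\rangle}\big)\,\dd x=\norm\varphi_p^p\int_{\mathbb T^J}h,
\]
as one checks on characters by means of the Riemann--Lebesgue lemma. Therefore, the boundedness of $S_\Gamma$ implies that
\[
\int_{\mathbb T^J}\norm[\Big]{\sum_jz_jT_{\lambda^j}u_j}_p^p\,\dd z\leqslant C\int_{\mathbb T^J}\norm[\Big]{\sum_jz_ju_j}_p^p\,\dd z.
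\]
By Khintchine's inequality,
\begin{equation}\label{eq:sq}
\norm[\Big]{\sum_j\abs{T_{\lambda^j}u_j}^2}_r\leqslant C\,\norm[\Big]{\sum_j\abs{u_j}^2}_r ,
\end{equation}
with $C$ independent of $J$, of the $\lambda^j$, and of the $u_j$. By continuity, \eqref{eq:sq} holds for arbitrary $\lambda^j\in\overline\Gamma\cap\Lambda_q$, not necessarily distinct.

The function $\ee^{-Q_\lambda}\chi_{\Ec_\lambda}$ is orthogonal to all the functions~\eqref{eq:fock} with $\alpha\neq0$. Hence, $P_\lambda(\ee^{-Q_\lambda}\chi_{\Ec_\lambda})=c\,\ee^{-Q_\lambda}$, where $c>0$ depends only on $n$. In addition, \eqref{eq:P} shows that $P_\lambda$ commutes with the operators $u\mapsto\ee^{2i\langle\lambda,\Im\Phi(\,\cdot\,,\omega)\rangle}u(\,\cdot\,-\omega)$, $\omega\in E$. Tensoring with a unit vector in the range of $\Pi_{\lambda^j}$, we then find $u_j$ such that
\[
\abs{u_j}^2\leqslant c_j\chi_{\omega_j+\Ec_{\lambda^j}}\qquad\text{and}\qquad\abs{T_{\lambda^j}u_j}^2=c^2c_j\,\ee^{-2Q_{\lambda^j}(\,\cdot\,-\omega_j)}.
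\]
Thus, \eqref{eq:ell} follows from~\eqref{eq:sq}.
\end{proof}

\begin{lem}\label{lem:a}
Alternative \textnormal{(a)} of Proposition~\ref{prop:dich} holds.
\end{lem}

\begin{proof}
Assume by contradiction that (b) holds, and let $U$ be the unit ball of $E$. Observe that~\eqref{eq:ell} remains valid, with the same constant, if the same linear automorphism is applied to all the ellipsoids. Applying $g_\nu^{-1}$ and passing to the limit, we may then replace the $\Ec_{\lambda^j}$ with the ellipsoids $\ee^{-t_jX}U$, for arbitrary $t_j\in\R$. Now, approximate convolutions in $L^r$ with finite sums of translates. Since $\det\ee^{-tX}=1$, we obtain
\begin{equation}\label{eq:shear}
\norm[\Big]{\sum_j\int_{12U}f_j(\,\cdot\,-\ee^{-t_jX}v)\,\dd v}_{r}\leqslant C\,\norm[\Big]{\sum_j\int_{U}f_j(\,\cdot\,-\ee^{-t_jX}v)\,\dd v}_{r}
\end{equation}
for all bounded compactly supported $f_j\geqslant0$ on $E$.

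Since $X$ is nilpotent and non-zero, there are real linear forms $\ell_1,\ell_2$ on $E$ such that $\abs{\ell_1}=1$, $\ell_1\circ X=0$, and $\ell_2\circ X=-\ell_1$. For $\eps>0$, the map $\pi_\eps=(\ell_1,\eps\ell_2)\colon E\to\R^2$ is onto, and
\[
\pi_\eps(\ee^{-(\tau/\eps)X}v)=\ell_1(v)(1,\tau)+(0,\eps\ell_2(v)).
\]
Take $\tau_j$, $R_j$, and $R'_j$ as in Lemma~\ref{lem:bes}. Let $h_j$ be the characteristic function of the middle part of $R_j$ of length $1$ (and full width). We apply~\eqref{eq:shear} with $t_j=\tau_j/\eps$ and $f_j(\zeta)=h_j(\pi_\eps\zeta)\chi_{[0,N]}(\abs{\zeta''})$, where $\zeta''$ is the orthogonal projection of $\zeta$ on $\ker\pi_\eps$. There is $N_0$, independent of $N$, such that the cut-off does not affect the integrals where $\abs{\zeta''}\leqslant N-N_0$, and makes them vanish where $\abs{\zeta''}>N+N_0$. Letting $N\to\infty$ and then $\eps\to0^+$, we get
\[
\norm[\Big]{\sum_j\int_{12U}h_j\big(\,\cdot\,-\ell_1(v)(1,\tau_j)\big)\,\dd v}_{L^r(\R^2)}\leqslant C\,\norm[\Big]{\sum_j\int_{U}h_j\big(\,\cdot\,-\ell_1(v)(1,\tau_j)\big)\,\dd v}_{L^r(\R^2)},
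\]
with the same constant $C$. The $j$-th term on the right is at most $\abs U\chi_{R_j}$, since $\frac12+\sqrt2<2$. If $y\in R'_j$, then $h_j(y-s(1,\tau_j))=1$ for $s$ in a subinterval of $[-11,11]$ of length at least $1/\sqrt2$. Hence, the $j$-th term on the left is at least $c\chi_{R_j'}$, where $c>0$ depends only on $n$. This contradicts Lemma~\ref{lem:bes} for large $L$.
\end{proof}

The third lemma is Fefferman's argument~\cite{Fefferman}, including the lemma which he attributes to Y.~Meyer; cf.~also~\cite[Section 5]{CP}.

\begin{lem}\label{lem:flat}
Let $\Sigma\subseteq\Lambda_q$ be a connected smooth hypersurface such that, near each point of $\Sigma$, the cone $\Gamma$ coincides with one side of $\Sigma$ up to a negligible set. Then, $\Sigma$ is contained in an affine hyperplane.
\end{lem}

\begin{proof}
Otherwise, there is a smooth curve $\lambda(t)$ in $\Sigma$ along which the inner unit normal $h(t)\in F$ (for some scalar product) satisfies $h'(0)\neq0$. Choose a bounded compactly supported $u$ such that $a(\lambda)\coloneqq\langle T_\lambda u\vert u\rangle$ does not vanish at $\lambda(0)$. The operator
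\[
g\mapsto\int_E\langle S_\Gamma(u\otimes g)(\zeta,\,\cdot\,)\vert u(\zeta)\rangle\,\dd\zeta
\]
is bounded on $L^p(F)$, and is given by the Fourier multiplier $a\chi_\Gamma$. By the Marcinkiewicz--Zygmund theorem, it is also bounded on $L^p(F;\ell^2)$. Modulating each component and then dilating, we see that the diagonal operators with multipliers $(a\chi_\Gamma)(\lambda(t_j)+\eps\,\cdot\,)$ are uniformly bounded on $L^p(F;\ell^2)$.

For $h\in F\setminus\{0\}$, denote by $\Hc_h$ the operator whose multiplier is the characteristic function of $\{\mu\colon\langle\mu,h\rangle>0\}$. Letting $\eps\to0^+$, and using Plancherel's theorem and Fatou's lemma, we obtain
\begin{equation}\label{eq:meyer}
\norm[\Big]{\sum_j\abs{\Hc_{h_j}g_j}^2}_r\leqslant C\,\norm[\Big]{\sum_j\abs{g_j}^2}_r
\end{equation}
for $h_j=h(t_j)$, whenever the $t_j$ are close to $0$. This inequality is preserved if the same element of $GL(F)$ is applied to all the $h_j$, and also under passage to non-zero limits of the $h_j$. Complete $h(0),h'(0)$ to a basis of $F$, take $t_j=\eps\tau_j$, divide the second coordinate by $\eps$, and let $\eps\to0^+$. Then, \eqref{eq:meyer} holds for $h_j=(1,\tau_j,0,\dots,0)$, hence on $\R^2$ for $h_j=(1,\tau_j)$. With the notation of Lemma~\ref{lem:bes}, the formula for the Hilbert transform of an interval shows that $\abs{\Hc_{h_j}\chi_{R_j}}\geqslant c\chi_{R_j'}$ for an absolute constant $c>0$. This is again a contradiction.
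\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
We may assume that $\Gamma\neq\emptyset$. The implication (1) $\implies$ (2) is obvious.

(2) $\implies$ (3). By duality and interpolation, we may assume that $p\in(2,\infty)$. Lemma~\ref{lem:a} then provides a set $\Bf$ as in Proposition~\ref{prop:dich}(a). Let $\Theta$ be a finite subset of $F\setminus\{0\}$ which generates $F$ and contains all the non-zero vectors $\Re\Phi(e_a,e_b)$, for every $(e_a)\in\Bf$. Let $W$ be the union of the hyperplanes of $F'$ which annihilate some element of $\Theta$.

Take $\lambda\in\Gamma\setminus W$, and expand $\zeta,\zeta'\in E$ in the corresponding basis. Since $\abs{\langle\lambda,\Re\Phi(e_a,e_b)\rangle}\leqslant Q_\lambda(e_a)^{1/2}Q_\lambda(e_b)^{1/2}$, we find that
\begin{equation}\label{eq:marc}
\abs{\Re\langle A_\mu\zeta\vert\zeta'\rangle}\leqslant C\max_{h\in\Theta}\frac{\abs{\langle\mu,h\rangle}}{\abs{\langle\lambda,h\rangle}}\;Q_\lambda(\zeta)^{1/2}Q_\lambda(\zeta')^{1/2}
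\end{equation}
for every $\mu\in F'$. By continuity, this holds for every $\lambda\in\overline\Gamma\setminus W$. Choosing $\mu\in\Gamma$, we see that $A_\lambda$ is invertible for every such $\lambda$, so that $\overline\Gamma\setminus W\subseteq\Lambda_q$.

Let $\Gamma^*$ be the interior of $\overline\Gamma$. Since $\Gamma$ is semialgebraic, $\overline\Gamma\setminus\Gamma$ is negligible, and there is a closed semialgebraic set $Y$ of codimension at least $2$ (possibly empty) such that $\partial\Gamma^*\setminus(W\cup Y)$ is a smooth hypersurface with finitely many components. Near each point of this hypersurface, $\Gamma^*$ occupies exactly one side, because $\Gamma^*$ is the interior of its closure. By Lemma~\ref{lem:flat}, each component lies in an affine hyperplane, which contains $0$ since $\partial\Gamma^*$ is a cone. Let $W'$ be the union of $W$ and of these hyperplanes.

The set $F'\setminus W'$ has finitely many components, and they are polyhedral cones. If $\Gamma_0$ is one of them, then $\Gamma_0\setminus Y$ is connected and does not meet $\partial\Gamma^*$. Hence, either $\Gamma_0\cap\Gamma$ is negligible or $\Gamma_0\subseteq\overline\Gamma\setminus W\subseteq\Lambda_q$. In the latter case $\Gamma_0$ is cancellation-free by~\eqref{eq:marc}, since $\abs{\langle\mu,h\rangle}\leqslant\abs{\langle\mu+\mu',h\rangle}$ for every $\mu,\mu'\in\Gamma_0$ and every $h\in\Theta$. This proves (3).

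(3) $\implies$ (1). \textsc{Step I.} Polyhedral subcones of a cancellation-free cone are cancellation-free. Therefore, up to a negligible set, $\Gamma$ is a finite disjoint union of cancellation-free simplicial cones, and it suffices to consider one of them. We may then assume that $F=\R^m$, that $\Phi=(\Phi_1,\dots,\Phi_m)$, and that $\Gamma=(0,\infty)^m$ is cancellation-free. Write $A_\lambda=\sum_i\lambda_iA_i$. Letting $\mu$ tend to the projection of $\lambda$ on the $i$-th axis, with $\mu'=\lambda-\mu$, we get $\lambda_i\abs{\Phi_i(\zeta)}\leqslant\kappa Q_\lambda(\zeta)$ for every $\lambda\in\Gamma$. Thus, the self-adjoint operators $K_i(\lambda)=\lambda_i\abs{A_\lambda}^{-1/2}A_i\abs{A_\lambda}^{-1/2}$ have norm at most $\kappa$, and
\begin{equation}\label{eq:pol}
\lambda_i\abs{\Phi_i(\zeta,\zeta')}\leqslant\kappa\,Q_\lambda(\zeta)^{1/2}Q_\lambda(\zeta')^{1/2}.
\end{equation}

Write $u\lambda=(u_1\lambda_1,\dots,u_m\lambda_m)$, and apply Lemma~\ref{lem:pert} with $A=A_\lambda$ and $H=\sum_i(u_i-1)K_i(\lambda)$, so that $A_H=A_{u\lambda}$. By Cauchy's estimates, there is $\delta\in(0,1)$ such that
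\begin{equation}\label{eq:rho}
\abs{A_{u\lambda}}=\abs{A_\lambda}^{1/2}\rho(\lambda,u)\abs{A_\lambda}^{1/2},\qquad\norm{\rho(\lambda,u)-I}\leqslant C\max_i\abs{u_i-1}\leqslant\frac12
\end{equation}
for every $\lambda\in\Gamma$ and every $u\in[1-\delta,1+\delta]^m$. In addition, every derivative in $u$ of $\rho(\lambda,u)$ and of $\Pi_{u\lambda}$ is bounded on this set, uniformly in $\lambda$.

If alternative (b) of Proposition~\ref{prop:dich} held (here $\Gamma^\sharp=\Gamma$), then~\eqref{eq:rho} would give $\abs{\ee^{tX}\zeta}=\abs\zeta$ for every $t$ and $\zeta$. Then, $X$ would be skew-symmetric and nilpotent, hence $0$. Therefore, (a) holds.

\textsc{Step II.} For $\lambda\in\Gamma$, set $B_\lambda=\Ec_\lambda\times\prod_i[-1/\lambda_i,1/\lambda_i]$. Let us prove that the maximal operator
\[
\Mc w(g)\coloneqq\sup_{\lambda\in\Gamma}\frac1{\abs{B_\lambda}}\int_{B_\lambda}\abs{w(gg')}\,\dd g'
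\]
is bounded on $L^\sigma(\Nc)$ for every $\sigma>1$. Fix $\lambda$, and take the corresponding basis $(e_a)\in\Bf$. Every $(\zeta,x)\in\Nc$ may be written uniquely as
\[
(s_1e_1,0)\cdots(s_{2n}e_{2n},0)(0,y),\qquad\text{with}\quad\zeta=\sum_as_ae_a,\quad y=x-2\sum_{a<b}\Im\Phi(s_ae_a,s_be_b),
\]
and this change of variables has a constant Jacobian, which depends only on the basis. If $(\zeta,x)\in B_\lambda$, then (a) gives $\abs{s_a}\leqslant CQ_\lambda(e_a)^{-1/2}$, and then~\eqref{eq:pol} gives $\abs{y_i}\leqslant C/\lambda_i$. The box defined by these inequalities has measure at most $C\abs{B_\lambda}$, since $\Ec_\lambda$ contains the convex hull of the points $\pm Q_\lambda(e_a)^{-1/2}e_a$. Hence,
\[
\Mc w\leqslant C\sum_{(e_a)\in\Bf}\Mc_1\cdots\Mc_{2n+m}w,
\]
where the $\Mc_l$ are the centred maximal operators for right translations along the one-parameter subgroups generated by the $e_a$ and by the coordinate axes of $F$. Each $\Mc_l$ is bounded on $L^\sigma(\Nc)$, by the Hardy--Littlewood theorem applied on each coset.

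\textsc{Step III.} Choose $b>1$ and a smooth function $\theta\geqslant0$, supported in $[1-\delta,1+\delta]$, so that $\sum_{j\in\Z}\theta(b^{-j}s)^3=1$ for every $s>0$. For $k\in\Z^m$, set $\theta_k(\mu)=\prod_i\theta(b^{-k_i}\mu_i)$, and define $\Delta_k$ by $(\Delta_kf)^\mu=\theta_k(\mu)f^\mu$. The Marcinkiewicz multiplier theorem and Khintchine's inequality, applied on each slice $\{\zeta\}\times F$, show that
\begin{equation}\label{eq:LP}
\norm[\Big]{\Big(\sum_k\abs{\Delta_kf}^2\Big)^{1/2}}_p\leqslant C_p\norm f_p\qquad(1<p<\infty).
\end{equation}
By~\eqref{eq:conv} and~\eqref{eq:P}, $S_\Gamma\Delta_kf=f*\psi_k$, where $\psi_k^\mu=\theta_k(\mu)\gamma_\mu\Pi_\mu$. Set $\lambda=(b^{k_1},\dots,b^{k_m})$ and $v=\abs{A_\lambda}^{1/2}\zeta$. Observe that $1/\abs{B_\lambda}$ is a constant multiple of $\lambda_1\cdots\lambda_m\det\abs{A_\lambda}$, so that the substitution $\mu=u\lambda$ gives
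\[
\psi_k(\zeta,x)=\frac{c_{n,m}}{\abs{B_\lambda}}\int_{\R^m}\theta_0(u)\det\rho(\lambda,u)\,\ee^{-\langle\rho(\lambda,u)v\vert v\rangle}\,\Pi_{u\lambda}\,\ee^{i\langle u\lambda,x\rangle}\,\dd u.
\]
By \textsc{Step I}, every derivative in $u$ of the amplitude is $O(\ee^{-\abs v^2/4})$, uniformly in $k$. Integrating by parts, we obtain
\[
\norm{\psi_k(\zeta,x)}\leqslant\frac C{\abs{B_\lambda}}\Big(1+Q_\lambda(\zeta)+\max_i\lambda_i\abs{x_i}\Big)^{-n-m-1}\leqslant C\sum_{j\geqslant0}2^{-j}\,\frac{\chi_{B_{2^{-j}\lambda}}(\zeta,x)}{\abs{B_{2^{-j}\lambda}}},
\]
since $\abs{B_{2^{-j}\lambda}}=2^{j(n+m)}\abs{B_\lambda}$. By the Cauchy--Schwarz inequality and Fubini's theorem, it follows that
\[
\int_\Nc\abs{f*\psi_k}^2\,w\leqslant C\int_\Nc\abs f^2\,\Mc w
\]
for every $w\geqslant0$, uniformly in $k$. Now, take $p\in(2,\infty)$. Summing over $k$, and using \textsc{Step II} with $\sigma=(p/2)'$, we infer by duality that
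\begin{equation}\label{eq:vv}
\norm[\Big]{\Big(\sum_k\abs{f_k*\psi_k}^2\Big)^{1/2}}_p\leqslant C\,\norm[\Big]{\Big(\sum_k\abs{f_k}^2\Big)^{1/2}}_p .
\end{equation}
Finally, $\langle S_\Gamma f\vert g\rangle=\sum_k\langle(\Delta_kf)*\psi_k\vert\Delta_kg\rangle$ for $f,g\in L^2$, by Plancherel's theorem. Hence, \eqref{eq:LP} and~\eqref{eq:vv} give $\abs{\langle S_\Gamma f\vert g\rangle}\leqslant C\norm f_p\norm g_{p'}$. Since $S_\Gamma$ is self-adjoint, it is bounded on both $L^p$ and $L^{p'}$.
\end{proof}

\section{Siegel Domains and Bounded Symmetric Domains}\label{sec:5}

We now draw some consequences in degree $0$, and then show that intermediate degrees behave differently.

\begin{cor}\label{cor:1}
Take $p\in(1,\infty)$, $p\neq2$. Then, the following hold:
\begin{enumerate}
\item[\textnormal{(1)}] the orthogonal projection onto the CR functions in $L^2(\Nc)$ is bounded on $L^p$ if and only if $\Lambda_0$ is polyhedral or empty;
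\item[\textnormal{(2)}] if $D_\Omega$ is a Siegel domain and $\Omega$ is semialgebraic, then the Cauchy--Szeg\H{o} projection of $D_\Omega$ is bounded on $L^p$ if and only if $\Omega$ is polyhedral.
\end{enumerate}
\end{cor}

\begin{proof}
The cones $\Lambda_0$ and $\Omega'$ are open, convex, and semialgebraic, and every polyhedral cone in $\Lambda_0$ is cancellation-free. If a non-empty open convex cone differs by a negligible set from a finite union of polyhedral cones, then its closure is the union of their closures. It is therefore finitely generated, so that the cone is polyhedral. Since $\Omega$ is polyhedral if and only if $\Omega'$ is, both assertions follow from Theorem~\ref{teo:main}.
\end{proof}

Recall that $D_\Omega$ is homogeneous when the group
\[
G=\{t\in GL(F)\colon t\Omega=\Omega\text{ and }t\Phi=\Phi\circ(g\times g)\text{ for some }g\in GL(E)\}
\]
acts transitively on $\Omega$. In this case $\Omega$ is a homogeneous cone, and is therefore defined by finitely many polynomial inequalities (cf.~\cite{Vinberg}).

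\begin{cor}\label{cor:2}
The Cauchy--Szeg\H{o} projection of a homogeneous Siegel domain $D_\Omega$ is bounded on $L^p$ for some $p\neq2$ if and only if $D_\Omega$ is linearly equivalent to a product of domains of the form $\{(\zeta,z)\in\C^d\times\C\colon\Im z>\abs\zeta^2\}$, $d\geqslant0$.
\end{cor}

\begin{proof}
One implication follows from Corollary~\ref{cor:1}. Conversely, assume that the projection is bounded for some $p\neq2$, so that $\Omega$ is polyhedral. The elements of $G$ which preserve each extreme ray of $\overline\Omega$ form a subgroup $G_1$ of finite index. Choose a basis of $F$ whose elements lie on extreme rays. Then, $G_1$ is a subgroup of the diagonal group $(0,\infty)^m$, and has finitely many orbits in the open orthant, which is contained in $\Omega$. Thus, $G_1$ has finite index in the divisible group $(0,\infty)^m$, and therefore coincides with it. It follows that every extreme ray lies on a coordinate axis, so that $\Omega=(0,\infty)^m$.

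Write $A_\lambda=\sum_i\lambda_iA_i$, so that $A_i\geqslant0$ and $\sum_iA_i>0$. The polynomial $\det A_\lambda$ is relatively invariant under the diagonal group, hence is a monomial of degree $n$. Its degree in $\lambda_i$ is the rank of $A_i$, so that these ranks add up to $n$. Consequently, the injective map $\zeta\mapsto(A_i^{1/2}\zeta)_i$ is an isomorphism of $E$ onto $\prod_iA_i(E)$, and gives the required equivalence.
\end{proof}

Let $D$ be a bounded symmetric domain in its circled realization. The compact group $K$ of its linear automorphisms acts transitively on the \v Silov boundary $\Sigma$. Let $\sigma$ be the $K$-invariant probability measure on $\Sigma$, and let $S_D$ be the orthogonal projection of $L^2(\sigma)$ onto the boundary values of $H^2(D)$. For irreducible domains of tube type, the following result is due to Ballesta Yag\"ue and Garrig\'os~\cite{BG}.

\begin{cor}\label{cor:3}
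Assume that $D$ is not biholomorphic to a product of balls, and take $p,r\in[1,\infty]$. Then, $S_D$ is bounded from $L^p(\sigma)$ to $L^r(\sigma)$ if and only if $r\leqslant2\leqslant p$.
\end{cor}

\begin{proof}
The condition is clearly sufficient. By duality and H\"older's inequality, it remains to show that $S_D$ is not bounded from $L^p$ to $L^1$ for any $p\in[1,2)$. Assume the contrary. By Nikishin's theorem (cf.~\cite[Chapter VI, \S\ 2]{GR}), a linear operator on $L^p$, $p\leqslant2$, which is continuous in measure is of weak type $(p,p)$ on some set of positive measure. Thus, there is $Y\subseteq\Sigma$ such that $\sigma(Y)>0$ and
\[
\sigma(Y\cap\{\abs{S_Df}>t\})\leqslant Ct^{-p}\norm f_p^p
\]
for every $f$ and every $t>0$. Apply this to $f\circ k$ and integrate over $k\in K$. Since $S_D$ commutes with $K$, we find that $S_D$ is of weak type $(p,p)$, hence bounded on $L^s(\sigma)$ for $s\in(p,2)$.

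The Cayley transform maps $D$ biholomorphically onto a homogeneous Siegel domain $D_\Omega$. By~\cite{Koranyi}, its inverse induces a diffeomorphism $c$ of $\Nc$ onto an open subset of $\Sigma$ of full measure, and there is a continuous nowhere vanishing function $j$ on $\Nc$ such that $f\mapsto j\cdot(f\circ c)$ is a unitary map of $L^2(\sigma)$ onto $L^2(\Nc)$ which intertwines $S_D$ and $S_{\Omega'}$. Hence, $\chi_VS_{\Omega'}\chi_V$ is bounded on $L^s(\Nc)$, where $V$ is a compact neighbourhood of the identity. Since $S_{\Omega'}$ commutes with the dilations $(\zeta,x)\mapsto(t\zeta,t^2x)$, it is bounded on $L^s(\Nc)$. By Corollary~\ref{cor:2}, $D$ is then biholomorphic to a product of balls, which is a contradiction.
\end{proof}

\begin{ex}\label{ex:1}
Take $E=\C^3$, $F=\R^2$, and $\Phi(\zeta)=\big(2\Re(\zeta_1\overline{\zeta_2}),\,\abs{\zeta_2}^2+2\Re(\zeta_1\overline{\zeta_3})\big)$, so that
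\[
A_\lambda=\begin{pmatrix}0&\lambda_1&\lambda_2\\ \lambda_1&\lambda_2&0\\ \lambda_2&0&0\end{pmatrix}\qquad\text{and}\qquad\det A_\lambda=-\lambda_2^3.
\]
Then, $\Lambda_1$ is the half-plane $\{\lambda_2>0\}$. Nonetheless, the Szeg\H{o} projection on $(0,1)$-forms is bounded on $L^p$ only for $p=2$.

Indeed, otherwise Theorem~\ref{teo:main} provides $c>0$ such that the cone $\{0<\lambda_2<c\lambda_1\}$ is cancellation-free. Take a small $\eps>0$, and write $\lambda=(1,\eps)$ as the sum of $(\frac12,\frac{3\eps}4)$ and $(\frac12,\frac\eps4)$. Applying the definition to both summands and subtracting, we get $\eps\abs{\Phi_2(\zeta)}\leqslant4\kappa Q_\lambda(\zeta)$ for every $\zeta$, whence $\eps\abs{\Phi_2(v,w)}\leqslant4\kappa Q_\lambda(v)^{1/2}Q_\lambda(w)^{1/2}$ for every $v,w$. Choose $v=(\eps^2,-\eps,1)$ and $w=(1,0,0)$. Then, $\Phi_2(v,w)=1$ and $A_\lambda v=(0,0,\eps^3)$, so that $Q_\lambda(v)=O(\eps^3)$. Thus, $\eps=O(\eps^{3/2})$ for $\eps\to0^+$, which is absurd.
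\end{ex}

\end{document}
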